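# The facilitated exclusion process in dimension d ≥ 2: freezing at low density and activity below density one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the facilitated exclusion process (conserved lattice gas) on $\mathbb Z^d$, started from the Bernoulli measure of density $\rho$. We prove that it freezes if $\rho<1/(2d)$. For every $d\ge2$ we also prove that it stays active if $1/2-\varepsilon_d<\rho<1$, for some $\varepsilon_d>0$, although frozen configurations exist at every density up to $1/2$. On a torus the freezing time is at most polynomial in the first regime, and at least nearly exponential in the volume in the second.

## 1. Introduction

In a configuration $\eta\in\{0,1\}^{\mathbb Z^d}$, a site is *active* if it is occupied and has an occupied neighbour. A jump $x\to y$ is *legal* if $x$ is active and $y$ is an empty neighbour of $x$. In the *facilitated exclusion process* (FEP) [1, 2], each legal jump occurs at rate 1. This is the symmetric nearest-neighbour model of [1], sped up by a factor $2d$.

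A configuration with no active site is *frozen*. The two *checkerboards* are frozen and have the largest possible density, $1/2$. The process *freezes* if every site changes finitely often, and *stays active* if every site changes infinitely often. We write $\mathbb P_\rho$ for the process started from the Bernoulli product measure of density $\rho$.

**Previous results.** For $d=1$ the critical density is $1/2$, and the final and stationary states are known explicitly; see [1] and its references. For $d\ge2$, simulations [2, 3, 4] indicate a critical density strictly between $0$ and $1/2$, about $0.3308$ when $d=2$ [3]. Ayyer, Goldstein, Lebowitz and Speer [1] single this out as an open problem. They remark that they cannot prove freezing even for $\rho<10^{-23}$. Erignoux, Shapira and Simon [5] reported in 2025 that nothing had been proved about the transition for $d\geq2$. I know of no earlier bounds other than the trivial ones, $0$ and $1/2$.

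Kim, Lee and Seo [6] treat a different model, in which the facilitating particle must lie directly behind the jumping one. On the torus of side $N$ they prove polylogarithmic absorption at sufficiently small density, and a transience time of at least $cN/\log N$ for $1/2<\rho<3/4$ and even $N$. For activated random walks and stochastic sandpiles, nontrivial bounds on both sides are known [7, 8, 9]. Those proofs use the abelian property, which the FEP does not have.

**Theorem 1.** *Let $d\ge1$ and $\rho<1/(2d)$. Under $\mathbb P_\rho$, the total number of jumps from the origin has finite mean. Almost surely the process freezes and its limit is a frozen configuration.*

**Theorem 2.** *For each $d\ge2$ there is $\varepsilon_d>0$ such that, for $1/2-\varepsilon_d<\rho<1$, the process stays active $\mathbb P_\rho$-almost surely, and*
$$\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)=1\big)\ge\rho-\tfrac12+\varepsilon_d\qquad\text{for all }t\ge0.$$

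**Theorem 3.** *Consider the FEP on $(\mathbb Z/N\mathbb Z)^d$, where $d\ge2$ and $N\geq 3$.*

*(a) From any configuration of density $\bar\rho<1/(2d)$, the mean freezing time is at most $CN^{d+2}/(1-2d\bar\rho)$.*

*(b) Let $\rho>1/2-\varepsilon_d$ and $\epsilon>0$. From Bernoulli initial data, the freezing time exceeds $\exp(N^{d-\epsilon})$ with probability tending to 1 as $N\to\infty$.*

Let $\rho_-$ be the largest density below which the process always freezes. Let $\rho_+$ be the smallest density such that it stays active throughout $(\rho_+,1)$. Then
$$\frac1{2d}\le\rho_-\le\rho_+<\frac12\qquad(d\ge2).$$
I do not prove that $\rho_-=\rho_+$, and I make no attempt to estimate $\varepsilon_d$.

**Method.** Theorem 1 uses the Coulomb ($H^{-1}$) energy, a classical Lyapunov function for nonlinear diffusion equations.

For Theorem 2, note that a frozen configuration of density near $1/2$ is locally a checkerboard almost everywhere. We show that the dynamics cannot build such a configuration. The main step (Section 4) is that activity can hardly pass through part of a checkerboard and leave it intact. Some of the vacancies it creates are refilled unusually late, and this pushes the electrostatic potential too low to recover. Section 5 turns this into a finite-volume estimate, and Section 6 extends that estimate to all scales by a renormalization of standard type.

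**Notation.** We write $|x|$ for the Euclidean norm and $\|x\|$ for the sup norm. Put $Q(x,r)=\{y:\|y-x\|\le r\}$ and $Q(r)=Q(0,r)$. Also put
$$\langle f,g\rangle=\sum_xf(x)g(x),\qquad \Delta f(x)=\sum_{y\sim x}(f(y)-f(x)).$$
The positive constants $c,C$ depend only on $d$.

Let $a_t(x)$ be the indicator that $x$ is active at time $t$, and let $u_t(x)=\int_0^ta_{t'}(x)\,dt'$. For $x\sim y$ we have $a(x)\eta(y)=\eta(x)\eta(y)$, so the net rate of jumps from $x$ to $y$ is $a(x)-a(y)$. This is the known gradient property [4, 5]. For finitely supported $f$ it says that
$$\langle f,\eta_t\rangle-\langle\Delta f,u_t\rangle\quad\text{is a martingale.}\tag{1}$$
Under $\mathbb P_\rho$ the trajectory is a factor of an i.i.d. field, so it is ergodic under translations. Its law is invariant under all lattice symmetries.

## 2. Freezing below density 1/(2d)

**Proof of Theorem 3(a).** Let $\mathcal E=\langle\eta-\bar\rho,(-\Delta)^{-1}(\eta-\bar\rho)\rangle$, so that $0\le\mathcal E\le CN^{d+2}$. A jump $x\to y$ adds $\delta_y-\delta_x$ to $\eta$. The energy of $\delta_y-\delta_x$ is the effective resistance of an edge, namely $(1-N^{-d})/d$. An active site has at most $2d-1$ legal jumps. Hence the drift of $\mathcal E$ is at most
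$$-2\langle a,\eta-\bar\rho\rangle+\frac{2d-1}d\sum_xa(x)=-\frac{1-2d\bar\rho}d\sum_xa(x).$$
Optional stopping gives the claim. ∎

**Proof of Theorem 1.** Fix $t$ and put $v(x)=\mathbb E[u_t(x)\mid\eta_0]$. By (1), $\Delta v=\mathbb E[\eta_t\mid\eta_0]-\eta_0$. Thus $0\le v\le t$ and $|\Delta v|\le1$. We will bound $\mathbb Ev(0)$ uniformly in $t$.

*Step 1: an energy inequality.* We show that
$$\tfrac1{2d}\,\mathbb Ev(0)\le\mathbb E[\eta_0(0)v(0)].\tag{2}$$
Define
$$\alpha_t=\mathbb Ea_t(0),\quad\beta_t=\mathbb E[\eta_t(0)\eta_t(e_1)],\quad F_t(z)=\mathbb E[a_t(0)\eta_t(z)],\quad\Sigma_t(z)=\operatorname{Cov}(\eta_t(0),\eta_t(z)).$$
Then $\alpha_t\le2d\beta_t$ and $F_t(0)=\alpha_t$. The mean rate of jumps across an edge is $2(\alpha_t-\beta_t)$. Applying the generator to $\eta(0)\eta(z)$ gives
$$\partial_t\Sigma_t=2\Delta\big(F_t-(\alpha_t-\beta_t)\delta_0\big).$$

For $\lambda>0$ let $G_\lambda=(\lambda-\Delta)^{-1}\delta_0$. Then $\pi_\lambda=\lambda G_\lambda$ is a probability measure and $\Delta G_\lambda=\pi_\lambda-\delta_0$. Therefore
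$$\partial_t\langle G_\lambda,\Sigma_t\rangle=2\langle\pi_\lambda,F_t\rangle-2(\alpha_t-\beta_t)\pi_\lambda(0)-2\beta_t.$$
As $\lambda\to0$, the Fourier transform of $\pi_\lambda$ tends boundedly to $0$ away from the origin. So $\pi_\lambda(0)\to0$ and, by ergodicity, $\langle\pi_\lambda,\eta_t\rangle\to\rho$ in $L^2$. The right side above thus tends boundedly to $2(\rho\alpha_t-\beta_t)$. Integrating in time,
$$\lim_{\lambda\to0}\langle G_\lambda,\Sigma_0-\Sigma_t\rangle\ge2\big(\tfrac1{2d}-\rho\big)\mathbb Ev(0).\tag{3}$$

The form $(f,g)=\sum_zG_\lambda(z)\mathbb E[f(0)g(z)]$ on jointly stationary fields is symmetric and positive semidefinite. Hence $(f,f)-(g,g)\le2(f,f-g)$. Taking $f=\eta_0-\rho$ and $g=\eta_t-\rho$ gives
$$\langle G_\lambda,\Sigma_0-\Sigma_t\rangle\le-2(f,\Delta v)=2\mathbb E[f(0)v(0)]-2\mathbb E[\langle\pi_\lambda,f\rangle v(0)].$$
The last term tends to $0$ as $\lambda\to0$. Together with (3), this proves (2).

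*Step 2: $v$ cannot concentrate on the initial particles.* Let $\Pi=I+\Delta/(4d)$ be the kernel of lazy random walk. Then $|\Pi^nv-v|\le n$ and $\max_z\Pi^n(0,z)\le Cn^{-d/2}$. Take a large integer $r_0$, and put $n_k=r_k^6$ and $r_{k+1}=r_k^7$. Define stationary fields by
$$f_0=\eta_0,\qquad p_k=\mathbb Ef_k(0),\qquad f_{k+1}=\mathbf 1\{\Pi^{n_k}f_k>p_k+r_k^{-1/4}\}.$$
By induction, $f_k(x)$ depends only on $\eta_0$ in $Q(x,r_k)$. Changing $\eta_0(z)$ therefore changes $\Pi^{n_k}f_k(0)$ by at most $c_z=\Pi^{n_k}(0,Q(z,r_k))$. We have
$$\sum_zc_z^2\le Cr_k^{2d}n_k^{-d/2}=Cr_k^{-d}.$$
McDiarmid's inequality [10] bounds the probability of exceeding the mean by $\epsilon$ by $\exp(-2\epsilon^2/\sum c_z^2)$. It gives $p_{k+1}\le\exp(-c\sqrt{r_k})$.

By stationarity and the symmetry of $\Pi$, with all fields evaluated at $0$,
$$\mathbb E[f_kv]\le n_kp_k+\mathbb E[(\Pi^{n_k}f_k)v]\le n_kp_k+(p_k+r_k^{-1/4})\mathbb Ev+\mathbb E[f_{k+1}v].$$
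Since $\mathbb E[f_kv]\le tp_k\to0$, iteration gives
$$\mathbb E[\eta_0v]\le\sum_{k\ge0}n_kp_k+\Big(\rho+\sum_{k\ge1}p_k+\sum_{k\ge0}r_k^{-1/4}\Big)\mathbb Ev.$$
Choose $r_0$ so large that the bracket is less than $1/(2d)$. The first sum is finite and does not depend on $t$. With (2), this gives $\mathbb Eu_\infty(0)<\infty$.

The mean number of jumps from $0$ is at most $2d\,\mathbb Eu_\infty(0)$, so the process freezes. The limit has no active site, because $u_\infty$ is finite everywhere. ∎

## 3. Tools for Theorem 2

From now on $d\ge2$. A set is *quiet* in a time interval if it contains no active site at any time of that interval.

### 3.1 Arbitrary boundary behaviour

A jump *meets* a finite set $B$ if it has an endpoint in $B$. A *$B$-chain* starts from an arbitrary configuration and evolves as follows. Before each step an opponent, who knows the past and may randomize, either stops the chain or resets the configuration outside $B$ arbitrarily. Then a uniformly chosen legal jump meeting $B$ is performed. If there is none, the chain stops.

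The FEP, observed at the jumps meeting $B$, is a $B$-chain. So is a $B'$-chain observed in this way, if $B'\supset B$. A $B$-chain restarted at a stopping time is, given the past, again a $B$-chain.

The *trace* on $B$ is the sequence of restrictions to $B$, recorded initially and after each jump meeting $B$. A *$B$-event* asserts that some finite initial segment of the trace lies in a prescribed set. For a $B$-event $E$, let $\overline{\mathbb P}(E)$ be the supremum of its probability over all $B$-chains. We call sets *separated* if no edge meets two of them.

**Lemma 4.** *Let $B_1,\dots,B_m\subset B$ be separated, and let $E_i$ be a $B_i$-event. In every $B$-chain, $\mathbb P(\bigcap_iE_i)\le\prod_i\overline{\mathbb P}(E_i)$.*

*Proof.* For a finite trace $h$ on $B_i$, let $V_i(h)$ be the supremum of the probability of $E_i$ over all continuations of $h$ by a $B_i$-chain. Whatever the configuration outside $B_i$, a uniformly chosen legal jump meeting $B_i$ does not increase $V_i$ on average.

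Each step of the $B$-chain meets at most one $B_i$. Given that it meets $B_i$, it is uniform among the legal jumps that do. So $\prod_iV_i$ is a supermartingale. Its initial value is at most $\prod_i\overline{\mathbb P}(E_i)$, and it equals 1 once all the $E_i$ have occurred. ∎

In bounding $\overline{\mathbb P}$ we may assume that the opponent never stops voluntarily. We may also insert exponential waiting times, so that each legal jump meeting $B$ has rate 1. In this continuous-time version, (1) holds for all $f$ supported in $B$. We use continuous time up to the end of Section 5.1.

### 3.2 Test functions

Let $G$ be the lattice Green function, with $-\Delta G=\delta_0$. For $d=2$ this means $-1/4$ times the potential kernel. By [11, Theorems 4.3.1 and 4.4.4], $G=\mathcal G+O(|z|^{-d})$, where
$$\mathcal G(z)=-\tfrac1{2\pi}\log|z|+\text{const}\quad(d=2),\qquad\mathcal G(z)=c_d|z|^{2-d}\quad(d\ge3).$$
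The interior difference estimates for harmonic functions [11, Theorem 6.3.8] give $|\nabla^jG(z)|\le C_j|z|^{2-d-j}$ for differences of any order $j\ge1$. Rescaling and the Arzelà–Ascoli theorem then give $\nabla^jG=\partial^j\mathcal G+o(|z|^{2-d-j})$.

Fix a smooth radial function $0\le\chi\le1$, equal to 1 on $\{|x|\le1/2\}$ and to 0 on $\{|x|\ge3/4\}$. For large $L$ define
$$K_L(z)=\chi(z/L)\Big(G(z)+\frac{\mathbf 1_{d=2}}{2\pi}\log L\Big),\qquad\phi_L=\Delta K_L+\delta_0.$$
Both functions are even and vanish for $|z|>4L/5$. They have the following properties, where $e$ is any unit lattice vector.

* **(K1)** $|\phi_L|\le CL^{-d}$, $\ |\nabla^3\phi_L|\le CL^{-d-3}$, and $\sum_z|\nabla^3K_L(z)|\le C$.
* **(K2)** $-C\le K_L(z)\le C\log\frac{2L}{1+|z|}$ on the support of $K_L$, and $K_L(0)-K_L(e)=\frac1{2d}$.
* **(K3)** $\Gamma_L:=\sum_z(K_L(z+e)-K_L(z))^2=\frac{\mathbf 1_{d=2}}{4\pi}\log L+O(1)$.
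* **(K4)** If $y\sim y'$ and $C\le|y|\le L/4$, then some third-order difference $f$ of $K_L$ satisfies $|f(y)-f(y')|\ge c|y|^{-d-2}$.

Properties (K1) and (K2) follow directly from the estimates on $G$. Property (K3) follows from $d\,\Gamma_L=\langle K_L,-\Delta K_L\rangle=K_L(0)-\langle K_L,\phi_L\rangle$.

For (K4), suppose that all third derivatives of $\partial_e\mathcal G$ vanish at some $x\ne0$. By Euler's identity for homogeneous functions, its second and first derivatives also vanish there. But the Hessian of $\mathcal G$ is a nonzero multiple of $I-d\,xx^{T}/|x|^2$, which is invertible. This contradiction, with homogeneity and compactness of the sphere, gives (K4).

We also need a barrier. For large integers $r<L$ put
$$b_{r,L}(z)=\big(\max(|z|,r/2)^{1-d}-L^{1-d}\big)_+.$$
Since $\Delta|z|^{1-d}=(d-1+o(1))|z|^{-d-1}$, we have
$$0\le b_{r,L}\le(r/2)^{1-d},\qquad\sum_zb_{r,L}(z)\le CL,\qquad\Delta b_{r,L}\ge cL^{-d-1}\mathbf 1_{\{|z|\le L\}}\ \text{ off }Q(r).\tag{4}$$

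**Lemma 5.** *In a $B$-chain with $B\supset Q(L)$, let $\theta$ be the first time that $Q(r)$ contains an active site. Then*
$$\mathbb E\sum_{|z|\le L}u_\theta(z)\le CL^{d+2}.$$
*The probability that at least $mL^{d+2}$ jumps start in $\{|z|\le L\}$ by time $\theta$ is at most $2e^{-cm}$.*

*Proof.* Apply (1) to $b_{r,L}$, stop at $\theta$, and use (4). This gives the first bound. So the mean number of the jumps in question is at most $CL^{d+2}$. Markov's inequality and repeated restarting give the second bound. ∎

Finally, we use the following consequence of the edge-isoperimetric inequality in a grid [12].

* **(I)** If a discrete cube in dimension $d\ge2$ is split into two classes with at least $m$ vertices each, then each class has at least $c\sqrt m$ vertices adjacent to the other.

## 4. Activity does not leave a checkerboard intact

Put $A=10d$. Let $\mathcal T(x,\ell)$ be the $Q(x,A\ell)$-event that, for some time $t$ and some checkerboard $\xi$:

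* $\eta_0=\eta_t=\xi$ on $Q(x,A\ell)$;
* $Q(x,\ell)$ is quiet in $[0,t]$, but $Q(x,2\ell)$ is not.

Write $p(\ell)=\overline{\mathbb P}(\mathcal T(0,\ell))$. On $\mathcal T(0,\ell)$ the activity must cross an annulus:
$$\text{for each integer }i\in(2\ell,3\ell),\text{ some jump in }[0,t]\text{ starts at sup norm }i\text{ or }i+1.\tag{5}$$
Indeed, the configuration on $Q(i)$ must change, and the first jump meeting $Q(i)$ cannot start in $Q(i-1)$.

**Proposition 6.** *$p(\ell)\to0$ as $\ell\to\infty$.*

*Proof.* Consider any $Q(A\ell)$-chain with $\eta_0=\xi$ on $Q(A\ell)$. All estimates below are uniform in the opponent. Call a site *even* if it is occupied in $\xi$. Let $\tau$ be the first time $t$ that witnesses $\mathcal T(0,\ell)$. Set
$$g=\log\ell,\quad s=\lfloor\ell/g^5\rfloor,\quad m=\lceil g^2\rceil,\quad V=\frac{0.97\,g}{2d},\quad H=0.98\,g,\quad n=\lceil\ell^{0.99}\rceil.$$

**Step 1: there is little activity before $\tau$.** If $h>0$ and $h=1$ off $Q(A\ell)$, then
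$$W_t=\exp\big(\langle\log h,\eta_t-\eta_0\rangle-\langle\Delta h/h,u_t\rangle\big)$$
is a supermartingale. Indeed, its drift is $W_t$ times
$$-\sum_{\text{edges }xy}\eta_t(x)\eta_t(y)\Big(\frac{h(y)}{h(x)}+\frac{h(x)}{h(y)}-2\Big)\le0.$$

For a probability measure $\mu$ on $Q(3\ell)$, take
$$h=1-\tfrac12(\ell/2)^{d-1}b_{\ell,5d\ell}+c_0K_\ell*\mu.$$
The barrier contributes at least $c\ell^{-2}$ to $-\Delta h$ on $Q(4\ell)\setminus Q(\ell)$. The function $\phi_\ell*\mu$ is supported in $Q(4\ell)$ and bounded by $C\ell^{-2}$. So for a small constant $c_0$ we have $h\ge1/4$, and $-\Delta h\ge c_0\mu$ off $Q(\ell)$.

At time $\tau$ the first term in the exponent of $W$ vanishes, and $u_\tau=0$ on $Q(\ell)$. Hence, for $\lambda>0$,
$$\mathbb P\big(\tau<\infty,\ c_0\langle\mu,u_\tau\rangle\ge\lambda\max h\big)\le e^{-\lambda}.$$

We apply this in two ways. First, let $\mu$ run over the point masses, for which $\max h\le Cg$, and take $\lambda=(d+1)g$. Second, cover $Q(3\ell)$ by $Cg^{5d}$ subcubes of radius $s$ with bounded overlap, and let $\mu$ run over their uniform measures. For these $\max h\le C\log g$ by (K2), and we take $\lambda=6d\log g$.

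By a union bound, outside an event of probability $o(1)$, $\tau<\infty$ implies
$$\max_{Q(3\ell)}u_\tau<C_1g^2,\qquad|\phi_s*u_\tau(x)|\le C(\log g)^2\ \text{ whenever }Q(x,s)\subset Q(3\ell).\tag{6}$$
Let $T$ be the first time that $\max_{Q(3\ell)}u_t$ reaches $C_1g^2$.

**Step 2: many vacancies are created at low potential.** For $1\le j\le m$ put $\varrho_j=2\ell+(j-\frac12)\ell/m$, and define the shell
$$S_j=\{x:\ |\,\|x\|-\varrho_j|\le\ell/(4m)\}.$$
The $2s$-neighbourhoods of the shells are disjoint and lie in $Q(3\ell)$. On the shells define the *potential*
$$X_t=K_s*(\eta_t-\eta_0)-\phi_s*u_t.$$
By (1), $X_t(x)+u_t(x)$ is a martingale. A jump $y\to y'$ changes $X(x)$ by $K_s(x-y')-K_s(x-y)$.

Call a jump at time $t$ *low* if it starts at an even site $x$ of a shell and $X_{t-}(x)\le V$. Let $T_j$ be the time of the $n$th low jump from $S_j$. We claim that
$$\mathbb P(\tau<T\wedge T_j)\le Cg^4\ell^{-0.01}.\tag{7}$$

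Fix $j$ and use the weight
$$\omega(x)=\exp\big(-g^4\,|\,\|x\|-\varrho_j|/\ell\big)\mathbf 1_{S_j}(x).$$
For $\|x-x'\|\le s$ it satisfies $\omega(x')\le(1+o(1))\omega(x)+e^{-g^2/5}$.

Give each jump the weight of its even endpoint. Let $J$ be the total weight of the jumps *out of* even sites up to time $T\wedge T_j$. Even sites are initially occupied, so the total weight of all jumps up to that time is at most $2J$. The mean number of jumps from $Q(3\ell)$ up to time $T$ is at most $C\ell^dg^2$. In particular $\mathbb EJ<\infty$.

Let $\Phi_t=\sum_x\omega(x)X_t(x)_+^2$, so that $\Phi_0=0$. Since $(z+\delta)_+^2\le z_+^2+2z_+\delta+\delta^2$, the drift of $\Phi$ is at most
$$-2\sum_x\omega(x)X(x)_+a(x)+\sum_{y\to y'\text{ legal}}\ \sum_x\omega(x)\big(K_s(x-y')-K_s(x-y)\big)^2.$$
In the first term, $a(x)$ is at least $1/(2d-1)$ times the rate of jumps out of $x$. The low jumps contribute at most $n$ to $J$, and the other jumps counted in $J$ start at potential above $V$. In the second term, a jump of weight $w$ contributes at most $\Gamma_s\big((1+o(1))w+e^{-g^2/5}\big)$, and it contributes nothing unless it starts in $Q(3\ell)$.

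Since $\Phi\ge0$, optional stopping gives
$$\frac{2V}{2d-1}(\mathbb EJ-n)\le(2+o(1))\Gamma_s\,\mathbb EJ+o(1).$$
For $d\ge3$ we have $\Gamma_s=O(1)$. For $d=2$ we have
$$\frac{2V}{3}=\frac{0.97}6\,g>0.161\,g,\qquad2\Gamma_s=\Big(\frac1{2\pi}+o(1)\Big)g<0.160\,g.$$
In both cases it follows that $\mathbb EJ\le Cn$.

On $\{\tau<T\wedge T_j\}$, apply (5) to the integers $i$ with $|i-\varrho_j|\le\ell/g^4$. This gives $J\ge c\ell/g^4$. Markov's inequality now proves (7).

Let $E$ be the event that $\tau<\infty$, that (6) holds, and that $T_j\le\tau$ for every $j$. By Step 1 and (7), it remains to show that $\mathbb P(E)\to0$.

**Step 3: delaying one vacancy per shell hardly changes the law.** This step is a second-moment planting argument. For $i\le n$, let the $i$th low jump from $S_j$ occur at time $t_{ji}$ and vacate the site $x_{ji}$. While that site is empty, it is refilled at rate $\sum_{y\sim x_{ji}}a(y)$.

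Let $\Lambda^{ji}_t$ be the integral of this rate from $t_{ji}$ to $t$, stopped when the site is refilled or the integral reaches $H$. Set $\Lambda^{ji}_t=0$ for $t<t_{ji}$. Define $Z^{ji}_t=0$ if the site has been refilled by time $t$ with $\Lambda^{ji}<H$, and $Z^{ji}_t=\exp(\Lambda^{ji}_t)$ otherwise.

Each $Z^{ji}$ is a martingale of finite variation, with mean 1 and bounded by $e^H$. No two of them jump at the same time. So any product of distinct ones is also a martingale of mean 1.

For $I=(i_1,\dots,i_m)\in\{1,\dots,n\}^m$, let $\mathbb P^I$ have density $\prod_jZ^{ji_j}_\infty$ with respect to $\mathbb P$. By Girsanov's theorem for jump processes, under $\mathbb P^I$ the jumps into $x_{ji_j}$ are suppressed from time $t_{ji_j}$ until $\Lambda^{ji_j}$ reaches $H$. All other rates are unchanged.

The average $\bar Z$ of these $n^m$ densities has mean 1, and
$$\mathbb E\bar Z^2\le n^{-2m}\sum_{I,I'}e^{H\#\{j:\,i_j=i_j'\}}\le(1+e^H/n)^m=1+o(1),$$
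because $e^H/n\le\ell^{-0.01}$. Thus $\mathbb E|\bar Z-1|\to0$, and
$$\mathbb P(E)\le\max_I\mathbb P^I(E)+o(1).\tag{8}$$

**Step 4: the potential at the delayed vacancies does not recover.** Fix $I$, and write $x_j,t_j,\Lambda^j$ for the objects it selects. By (K2), a jump into $x_j$ would raise $X(x_j)$ by $1/(2d)$. The jumps suppressed in other shells do not affect $X(x_j)$. So, under $\mathbb P^I$,
$$M^j_t=\mathbf 1_{\{t\ge t_j\}}\Big(X_t(x_j)-X_{t_j}(x_j)+u_t(x_j)-u_{t_j}(x_j)+\frac{\Lambda^j_t}{2d}\Big)$$
is a martingale.

Its predictable quadratic variation up to time $T$ is at most $2d\,\Gamma_sC_1g^2\le Cg^3$. Different $M^j$ have no common jumps. Hence $\sum_jM^j_{t\wedge T}$ has variance at most $Cmg^3$.

On $E$ we have $\tau<T$, and every $x_j$ is refilled by time $\tau$. Under $\mathbb P^I$ this forces $\Lambda^j_\tau=H$. Also $X_{t_j}(x_j)\le V$, because the jump at $t_j$ is low and itself lowers $X(x_j)$. Finally $X_\tau(x_j)\ge-C(\log g)^2$ by (6). Thus on $E$, for every $j$,
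$$M^j_\tau\ge\frac H{2d}-V-C(\log g)^2\ge cg.$$
Doob's inequality gives $\mathbb P^I(E)\le Cmg^3/(mg)^2\le C/g$. With (8), this completes the proof. ∎

A *cell* is a cube $Q(x,\ell)$ with $x\in\ell\mathbb Z^d$. Two cells are neighbours if their centres are at Euclidean distance $\ell$. The neighbours of $Q(x,\ell)$ lie in $Q(x,2\ell)$.

**Corollary 7.** *There is $\gamma\in(0,1)$ such that $p(\ell)\le\exp(-\ell^\gamma)$ for arbitrarily large $\ell$.*

*Proof.* Suppose that $\mathcal T(0,M\ell)$ occurs, and consider the cells centred in $Q(3M\ell)$. At least $M$ of them are quiet. By (5), at least $cM$ are not. By (I), at least $c\sqrt M$ quiet cells have a neighbour that is not quiet, and $\mathcal T(x,\ell)$ occurs at each of their centres $x$.

Fix $M$ so large that two of these centres must have separated cubes $Q(x,A\ell)$. Lemma 4 then gives
$$p(M\ell)\le C_2\,p(\ell)^2,\qquad C_2=(6M+1)^{2d}.$$
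By Proposition 6, choose $\ell_0$ with $C_2p(\ell_0)\le1/e$. Iteration gives $p(M^k\ell_0)\le\exp(-2^k)$. ∎

## 5. A finite-volume estimate

Let $\ell$ be a large value given by Corollary 7, and set
$$L=\ell^{d+3},\qquad r=L^{10d},\qquad R=r^2.$$

### 5.1 Removing a defect next to a quiet cube

For a checkerboard $\xi$, let $\mathcal U(x,\xi)$ be the $Q(x,L)$-event that:

* $\eta_0$ differs from $\xi$ somewhere in $Q(x,A\ell)$;
* for some $t$, we have $\eta_t=\xi$ on $Q(x,L)$, and $Q(x,\ell)$ is quiet in $[0,t]$.

**Lemma 8.** $\overline{\mathbb P}(\mathcal U(x,\xi))\le1-c\ell^{-d-2}$.

*Proof.* Take $x=0$. For each third-order difference $f$ of $K_L$, put $Y^f_t=\langle f,\eta_t-\xi\rangle$. By (K1), $|Y^f|\le C$.

On $\mathcal U(0,\xi)$, some jump meets $Q(A\ell)$ by the witnessing time, and it starts outside $Q(\ell)$. By (K4), it changes some $Y^f$ by at least $2\epsilon$, where $\epsilon=c\ell^{-d-2}$. Let $\sigma$ be the first time that $|Y^f|\ge\epsilon$ for some $f$, and fix such an $f$. On $\mathcal U(0,\xi)$, the time $\sigma$ is finite, and afterwards $Y^f$ hits $0$ while $Q(\ell)$ is still quiet.

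Restart the chain at $\sigma$. Let $\theta$ be the first time that $Y^f=0$ or that $Q(\ell)$ contains an active site. Off $Q(\ell)$ we have $|\Delta f|\le CL^{-d-3}\mathbf 1_{\{|z|\le L\}}$. So (1) and Lemma 5 give, for every $t$,
$$|\mathbb EY^f_{t\wedge\theta}|\ge\epsilon-C/L\ge\epsilon/2.$$
Hence $\mathbb P(Y^f_{t\wedge\theta}=0)\le1-c\epsilon$. Now let $t\to\infty$. ∎

### 5.2 Crystallization

From here on, time in a $B$-chain counts steps. Say that a site $x$ *crystallizes in $[t',t]$* if:

* $\eta_t$ is a checkerboard on $Q(x,2R)$;
* none of the cubes $Q(y,r)$ with $y\in Q(x,R)$ is quiet in $[t',t]$.

**Proposition 9.** *In any $Q(2R)$-chain, the probability that $0$ crystallizes in $[0,t]$ for some $t\le n$ is at most $CnR^{2d}e^{-\ell^\gamma}$.*

*Proof.* We consider only cells centred in $Q(R)$. Suppose that $0$ crystallizes in $[0,t]$, with final checkerboard $\xi$. Let $j$ be the least integer such that some cube $Q(y,r)$ with $y\in Q(R)$ is quiet in $[j,t]$. Then $1\le j\le t$.

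There are more than $r$ cubes $Q(y',r)$ with $y'\in5r\mathbb Z^d\cap Q(R/2)$. None of them is quiet in $[j-1,t]$, and the $j$th jump affects activity in at most one of them. So at least $r$ cells are not quiet in $[j,t]$.

Take a union bound over $j,y,\xi$, which gives a factor $CnR^d$, and restart the chain at step $j$. It suffices to show that, from any fixed initial configuration, the following event $E$ has probability at most $CR^de^{-\ell^\gamma}$: for some $t$,

* $\eta_t=\xi$ on $Q(2R)$;
* $Q(y,r)$ is quiet in $[0,t]$;
* at least $r$ cells are not quiet in $[0,t]$.

Call the cell $Q(x,\ell)$ *clean* if $\eta_0=\xi$ on $Q(x,A\ell)$. Let $\mathcal S$ be the smallest set of cells that contains all cells inside $Q(y,r)$ and contains the neighbours of each of its clean members. This set is deterministic and has at least $r/(2\ell)$ members.

The probability that $\mathcal T(x,\ell)$ occurs at some cell centre is at most $CR^de^{-\ell^\gamma}$. Suppose that none of these events occurs, but $E$ does. Then the neighbours of a clean quiet cell are quiet, so every cell of $\mathcal S$ is quiet. In particular, at least $r$ cells lie outside $\mathcal S$.

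By (I), at least $c\sqrt{r/\ell}\ge cL^{4d}$ cells of $\mathcal S$ have a neighbour outside $\mathcal S$. These cells are not clean. We can choose $L^2$ of them, deterministically, so that their cubes $Q(x,L)$ are separated. The event $\mathcal U(x,\xi)$ occurs at each chosen centre. By Lemmas 4 and 8, this has probability at most
$$(1-c\ell^{-d-2})^{L^2}\le e^{-\ell}.\qquad∎$$

## 6. Renormalization and conclusion

Define
$$R_k=R^{2^k},\qquad D_k=\{0,\dots,R_k-1\}^d,\qquad B_k=Q(AR_k).$$
Put $\delta_0=1/4$ and $\delta_{k+1}=\delta_k+1/R_k$, so that $\delta_k\le1/2$ for all $k$.

Let $\mathcal A_k(n)$ be the $B_k$-event that, for some $t\le n$, at least a fraction $\delta_k$ of the sites of $D_k$ crystallize in $[0,t]$. Put
$$q_k=\sup_{n\ge1}\overline{\mathbb P}(\mathcal A_k(n))/n.$$

**Proposition 10.** *If $\ell$ is chosen large enough, then $q_k\le R_k^{-(9d+21+k)}$ for all $k\ge0$.*

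*Proof.* Proposition 9 gives $q_0\le CR^{3d}e^{-\ell^\gamma}$. This suffices for $k=0$, since $R$ is a fixed power of $\ell$.

Suppose that $\mathcal A_{k+1}(n)$ occurs, with witnessing time $t$. Let $j\ge1$ be the least integer such that some cube $Q(y,r)$ with $y\in Q(2R_{k+1})$ is quiet in $[j,t]$. Such a $j\le t$ exists, because some site crystallizes. By minimality of $j$, every site of $D_{k+1}$ that crystallizes in $[0,t]$ also crystallizes in $[j-1,t]$.

Take a union bound over the $n$ possible values of $j$. For fixed $j$ there are two cases.

*Case 1: more than $R_{k+1}^{d+3}$ of the steps $j,\dots,t$ start in $Q(2R_{k+1})$.* Apply Lemma 5 from step $j$, centred at $y$ and with outer radius $4dR_{k+1}$. Summing over $y$, this case has probability at most $CR_{k+1}^de^{-cR_{k+1}}$.

*Case 2: at most $R_{k+1}^{d+3}$ of these steps start there.* Tile $D_{k+1}$ by $R_k^d$ translates of $D_k$. In at least $R_k^{d-1}$ of the tiles, a fraction at least $\delta_k$ of the sites crystallize in $[j-1,t]$. Three of these tiles have separated translates of $B_k$. Every jump meeting those translates starts in $Q(2R_{k+1})$. So the three corresponding translates of $\mathcal A_k(R_{k+1}^{d+3})$ occur for the chain restarted at step $j-1$.

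Using Lemma 4 in Case 2, and $R_{k+1}=R_k^2$, we obtain
$$q_{k+1}\le CR_{k+1}^de^{-cR_{k+1}}+\big(R_k^{3d+6}q_k\big)^3.$$
If $R$ is large and the claim holds for $k$, then each term is at most $\frac12R_{k+1}^{-(9d+22+k)}$. ∎

Fix such an $\ell$, and define
$$\varepsilon_d=\frac1{8d(4R+1)^d}.$$
Call $x$ *seeded* if every cube $Q(y,r)$ with $y\in Q(x,R)$ contains an active site at time 0. For Bernoulli initial data with $\rho\ge1/4$, a site fails to be seeded with probability at most $CR^d(15/16)^r$. We may assume that this is at most $1/10$.

**Proof of Theorem 2.** Fix a real time $t$. The mean number of jumps meeting $B_k$ by time $t$ is at most $CtR_k^d$. Apply Proposition 10 with $n=R_k^{d+1}$. By translation invariance,
$$\mathbb P_\rho(0\text{ crystallizes in }[0,t])\le\tfrac12+R_k^{d+1}q_k+Ct/R_k.$$
Letting $k\to\infty$ shows that the left side is at most $1/2$.

If $0$ is seeded and $\eta_t$ is a checkerboard on $Q(2R)$, then $0$ crystallizes in $[0,t]$. So with probability at least $1/4$, $\eta_t$ is not a checkerboard on $Q(2R)$. In that case some edge of $Q(2R)$ has equal values at its endpoints. By symmetry,
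$$2\varepsilon_d\le\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)\big)=1-2\rho+2\,\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)=1\big).$$
This is the stated inequality.

It remains to show that every site changes infinitely often. We have just seen that $\mathbb Eu_t(0)/t$ is bounded below by a positive constant. Since $u_t(0)\le t$, it follows that $u_\infty(0)=\infty$ with positive probability.

By the conditional Borel–Cantelli lemma, a given jump occurs infinitely often if and only if its integrated rate diverges. If $u_\infty(x)<\infty$, then $x$ changes finitely often. Then $\int_0^\infty|a_t(x)-a_t(y)|\,dt<\infty$ for each $y\sim x$, so $u_\infty(y)<\infty$ as well. Thus $u_\infty$ is either finite everywhere or infinite everywhere. By ergodicity, it is almost surely infinite everywhere.

Now suppose that some site $x$ changes finitely often. Since $u_\infty(x)=\infty$, it is eventually always occupied. Whenever an occupied site has both an occupied and an empty neighbour, the next change among the site and its neighbours is a jump from that site with probability at least $c$. So this situation eventually stops occurring at $x$.

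A jump changes at most one neighbour of $x$. Hence the neighbours of $x$ are eventually all empty forever or all occupied forever. The first alternative contradicts $u_\infty(x)=\infty$. By induction, every site is eventually always occupied. This last event is translation invariant, and it cannot have probability 1 because $\mathbb E\eta_t(0)=\rho<1$. So it has probability 0. ∎

**Proof of Theorem 3(b).** Assume $\epsilon<1$, and let $k$ be maximal with $R_k\le N^{\epsilon/(2d)}$. Then $R_k\ge N^{\epsilon/(4d)}$ and $k\to\infty$. By Proposition 10, $q_k$ decays faster than any power of $N$.

With probability tending to 1, the initial density exceeds $1/2-\varepsilon_d$ and at least $7/8$ of the sites are seeded. Fix such an initial configuration, and suppose that the torus is frozen after $t\le n$ jumps.

At most a fraction $2\varepsilon_d$ of the edges then have equal endpoints. So at most $1/4$ of the cubes $Q(x,2R)$ fail to be checkerboards, and at least $5/8$ of the sites crystallize in $[0,t]$. It follows that, in at least a quarter of the translates of $D_k$, at least half of the sites crystallize. Among these translates we can find $m=\lceil cN^{d-\epsilon/2}\rceil$ whose translates of $B_k$ are separated.

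Lemma 5 holds on the torus with outer radius $dN$: sum the barrier over its translates by $N\mathbb Z^d$. Repeat the two cases in the proof of Proposition 10, now using all cubes of radius $r$ on the torus, a threshold of $N^{2d+2}$ steps, and $m$ boxes in place of three. The probability of freezing within $n$ jumps is then at most
$$n\Big(2N^de^{-cN^d}+\big(N^{3d+2}q_k\big)^m\Big)\le n\exp(-cN^{d-\epsilon/2}).$$
Take $n=\lceil N^{d+1}\exp(N^{d-\epsilon})\rceil$, so that this bound tends to 0. The total jump rate is at most $2dN^d$. So with probability tending to 1, fewer than $n$ jumps occur by time $\exp(N^{d-\epsilon})$. ∎
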